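\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\UH{{\mathbb U}{\mathbb H}}
\DeclareMathOperator{\Hess}{Hess}

\title{Dehn fillings of hyperbolic $n$-manifolds: smooth nonpositive curvature from flattened Ford cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $2\pi$-theorem of Gromov--Thurston and Schroeder remains true, in every dimension $n\geq 3$, when horoball cusps are enlarged to Ford cusps. If all totally geodesic slices of the Ford cusps in the directions of the filling slopes have area greater than $2\pi$, then the filled manifold carries a smooth Riemannian metric of nonpositive curvature. Moreover:
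\begin{description}
\item[(a)] The curvature operator is nonpositive, and the only planes of zero curvature are those tangent to the filling cores;
\item[(b)] The hypothesis holds for all slopes longer than $6$, so the Riemannian $2\pi$-theorem holds with $6$ in place of $2\pi$;
\item[(c)] For a given cusp, $6$ can be replaced by a constant in $(4,6]$, read off from the ridges of the Ford domain;
\item[(d)] In every dimension, (a) can fail at length exactly $6$.
\end{description}
Aitchison obtained singular CAT(0) metrics on cusped manifolds by flattening their Ford cusps. We flatten only the $n-2$ directions transverse to the slope, and do so smoothly, using Codazzi tensors. The filling then becomes a problem about a family of surfaces.
\end{abstract}

{\footnotesize 2020 MSC. Primary: 53C21, 57K32; Secondary: 53C20, 20F67}

\section{Introduction}

Constant curvature is a rigid condition, and negative curvature a flexible one. Dehn filling exploits the difference: a complete hyperbolic metric can be bent so as to close up a cusp, provided that enough curvature is available. We determine how much is enough.

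The $2\pi$-theorem of Gromov and Thurston \cite{BH} states that filling a hyperbolic $3$-manifold along slopes longer than $2\pi$, measured on disjoint horoball cusps, gives a negatively curved manifold. Schroeder \cite{Sc} extended this to all dimensions. For $n\geq 4$ the cores of the filling are flat tori of dimension $n-2$, and the metric is nonpositively curved. Fujiwara and Manning \cite{FM} treat more general, singular, fillings with the same constant.

In dimension three, Agol \cite{Ag} and Lackenby \cite{La} lowered $2\pi$ to $6$ by estimating the areas of pleated surfaces, and Lackenby and Meyerhoff \cite{LM} lowered it further using finer data about the horoballs. These arguments give topological conclusions, and a metric comes only afterwards, from geometrization. For $n\geq 4$ there is no such step, and we know of no construction of a Riemannian metric that improves on $2\pi$. The problem is to decide whether $2\pi$ is the true threshold for Schroeder's theorem, and if not, to find it.

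The classical construction changes the metric only inside the horoball cusps. To do better one must use the curvature lying between them, and our way of doing so comes from Aitchison \cite{Ai}. He enlarges the cusps until they fill the manifold and meet along the Ford spine. He then replaces each of these Ford cusps by a Euclidean product, projecting its boundary vertically to a horosphere. All curvature is driven into the spine, where polar duality gives it the correct sign, and the result is CAT(0). His construction is dual to that of Epstein and Penner \cite{EP}, and related to that of Charney, Davis and Moussong \cite{CDM}. It does not concern fillings.

We apply this flattening only in the directions transverse to the slope. The two remaining directions form totally geodesic slices, which keep their total curvature but become very small compared with the flattened directions. Each slice is closed up by a negatively curved disc, which is possible when its area exceeds $2\pi$. The discs vary from slice to slice, but the disparity of scales makes this harmless.

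\section{Acknowledgement}

Besides the debt to \cite{Ai}, several ingredients are borrowed. The function $\min_v h_v$ used below is the support function of the Epstein--Penner convex hull. The correspondence between support functions, Codazzi tensors and convex hypersurfaces is classical; see \cite{OS,BS}. The height bound in Lemma \ref{ridge} underlies B\"or\"oczky's density estimate \cite{Bo}, which is also the source of the number $6$ in \cite{Ag,La}. The smoothing of a cone angle by a convex warping function is as in \cite{GT}. The case $n=3$ of Theorem \ref{sharp} goes back to an example in \cite{Ag}.

\section{Preliminaries and notation}

Let $M=\HH^n/\Gamma$, $n\geq 3$, be a complete non-compact hyperbolic manifold of finite volume, with metric $g$. Fix horoball neighbourhoods of all its cusps, with embedded and disjoint interiors. They lift to horoballs centred at the parabolic fixed points, which are dense in the sphere at infinity.

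For a parabolic point $v$, let $\UH_v=\{(X,z): X\in\R^{n-1},\ z>0\}$ be the upper half-space model in which the horoball at $v$ is $\{z\geq 1\}$. Put $h_v=1/z$, and regard this as a function on $\HH^n$. Then $\log h_v$ is the signed distance from the horoball, and
\begin{equation}\label{lin}
|\nabla h_v|=h_v,\qquad \Hess h_v=h_v\,g .
\end{equation}
In $\UH_v$, the horoball at $w\neq v$ is a Euclidean ball of diameter $d_w\leq 1$ resting on a point $X_w$, and
\begin{equation}\label{ratio}
\frac{h_v}{h_w}=\frac{d_w}{|X-X_w|^2+z^2},\qquad |X_w-X_{w'}|^2\geq d_wd_{w'}\quad (w\neq w').
\end{equation}

\begin{defn}
The \emph{Ford ball} at $v$ is $\{h_v\leq h_w \text{ for all } w\}$. It is the region $z\geq\zeta(X)$, where
$$\zeta(X)^2=\max_{w\neq v}\big(d_w-|X-X_w|^2\big).$$
Its quotient by the stabilizer $P$ of $v$ is a \emph{Ford cusp}. The graph of $\zeta$ is the \emph{floor}. A \emph{ridge point} is a point of the floor lying on two of the hemispheres $h_v=h_w$.
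\end{defn}

The function $\zeta$ is positive, continuous and $P$-invariant, and the maximum is locally finite. Below, compactness is always understood modulo $P$.

\begin{defn}
A \emph{slope} is a translation $s\in P$ generating a normal subgroup with $P/\langle s\rangle$ torsion-free. For a torus cusp this just means a primitive element. Its \emph{length} $|s|$ is its Euclidean length in $\R^{n-1}$.
\end{defn}

Write $X=(x,y)\in\R\times\R^{n-2}$, with $s(x,y)=(x+|s|,y)$. Elements of $P$ have the form $(x,y)\mapsto(\pm x+c,\gamma y)$, and the cusp section is a circle bundle over a closed flat $(n-2)$-manifold. \emph{Dehn filling} along $s$ replaces the cusp by the associated disc bundle, whose zero section is the \emph{core}.

\begin{defn}
The \emph{slices} are the totally geodesic planes $y=\text{const}$, taken modulo $s$. The \emph{Ford area} of $s$ is the least area of a slice of the Ford ball:
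$$A(s)=\min_y\int_0^{|s|}\frac{dx}{\zeta(x,y)} .$$
\end{defn}

A slice of the horoball $z\geq 1$ has area $|s|$. So the classical hypothesis $|s|>2\pi$ is also a condition on the areas of slices.

We regard a curvature tensor as a symmetric bilinear form on $\Lambda^2$, whose value on a unit simple bivector is the sectional curvature. A metric is \emph{strongly negative} if this form is negative definite.

We identify symmetric $2$-tensors with self-adjoint endomorphisms, using $g$. Such a tensor $B$ is \emph{Codazzi} if $(\nabla_ZB)W=(\nabla_WB)Z$. This is a linear condition. Since $g$ has curvature $-1$, it is satisfied by
$$B[h]:=h\,g-\Hess h$$
for every smooth function $h$. We write $g_B(Z,W)=g(BZ,BW)$.

\begin{lem}\label{codazzi}
If $B$ is Codazzi and positive definite, then $g_B$ is strongly negative.
\end{lem}

\begin{proof}
The connection $B^{-1}\circ\nabla\circ B$ preserves $g_B$, and the Codazzi equation says that it is torsion-free. Its curvature is $B^{-1}R(\cdot,\cdot)B$, where $R$ is the curvature of $g$. Hence the curvature form of $g_B$ is $-\Lambda^2B$.
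\end{proof}

\section{Statement of results}

\begin{thm}\label{main}
Let $N$ be obtained from $M$ by Dehn filling some or all of its cusps, along slopes of Ford area greater than $2\pi$. Then $N$ has a complete smooth Riemannian metric such that
\begin{itemize}
\item the curvature operator is nonpositive, and is negative definite off the cores;
\item the cores are flat and totally geodesic, and every plane of zero curvature is tangent to a core;
\item the metric is the original hyperbolic one far out in each unfilled cusp.
\end{itemize}
\end{thm}

\begin{thm}\label{length}
A slope $s$ has Ford area greater than $2\pi$ in each of the following cases:
\begin{itemize}
\item $|s|>6$;
\item $|s|=6$, and $\UH_v$ contains no straight row, parallel to $s$, of horoballs of diameter $1$ each tangent to the next;
\item $|s|>2\pi\sin\varphi/\varphi$, where $\cos\varphi$ is the greatest height of a ridge point. Here $\pi/6\leq\varphi<\pi/2$, so the bound lies in $(4,6]$.
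\end{itemize}
\end{thm}

\begin{cor}
In every dimension, filling all cusps along slopes longer than $6$ gives a closed Riemannian manifold of nonpositive curvature. Its universal cover is diffeomorphic to $\R^n$, its fundamental group is CAT(0), and the cores are $\pi_1$-injective. For $n=3$ the curvature is negative.
\end{cor}

The corollary follows from the two theorems and the Cartan--Hadamard theorem. Geometrization is not used, even for $n=3$.

\begin{thm}\label{sharp}
For every $n\geq 3$ there is a closed Dehn filling of a hyperbolic $n$-manifold with torus cusps, along slopes of length at least $6$, which has no nonpositively curved metric whose planes of zero curvature are all tangent to the cores.
\end{thm}

\section{Ford domains and their slices}

Over a line in $\R^{n-1}$, the floor is a chain of circular arcs. Each arc has to descend to a ridge before the next can begin, and this forces extra area.

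\begin{lem}\label{ridge}
Ridge points have height at most $\sqrt3/2$.
\end{lem}

\begin{proof}
Let $(X,z)$ lie on the hemispheres of radii $\rho=\sqrt{d_w}$ and $\rho'=\sqrt{d_{w'}}$. Write $z=\rho\cos\beta=\rho'\cos\beta'$ with $\beta,\beta'\in[0,\pi/2)$. By (\ref{ratio}) and the triangle inequality, $\rho\rho'\leq\rho\sin\beta+\rho'\sin\beta'$. Multiplying by $z/\rho\rho'$ gives $z\leq\sin(\beta+\beta')$. If $z>\sqrt3/2$, then $\beta,\beta'<\pi/6$, because $\rho,\rho'\leq1$. So $\sin(\beta+\beta')<\sqrt3/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{length}]
Let $\varphi\in(0,\pi/2)$ be any angle such that all ridge points have height at most $\cos\varphi$, and fix $y$. Over a component of $\{x:\zeta(x,y)>\cos\varphi\}$ the floor lies on a single hemisphere. So this component is an interval $|x-x_0|<b$, on which $\zeta^2=\varrho^2-(x-x_0)^2$, with $\varrho\leq 1$ and $b^2=\varrho^2-\cos^2\varphi\leq\sin^2\varphi$. By concavity of $\arctan$,
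$$\int_{x_0-b}^{x_0+b}\frac{dx}{\zeta}=2\arctan\frac{b}{\cos\varphi}\ \geq\ \frac{\varphi}{\sin\varphi}\,2b ,$$
with equality only if $\varrho=1$. Off these intervals, $1/\zeta\geq1/\cos\varphi>\varphi/\sin\varphi$. Summing over a period,
$$A(s)\geq\frac{\varphi}{\sin\varphi}\,|s| .$$
This gives the third case. By Lemma \ref{ridge} we may take $\varphi=\pi/6$, so $A(s)\geq\frac\pi3|s|$, which gives the first. If equality holds here, then some line is filled by consecutive intervals with $b=1/2$ and $\varrho=1$. The corresponding horoballs have diameter $1$, and rest on that line at unit spacing. This gives the second case.
\end{proof}

\section{The smoothed Ford spine}

Heuristically, the tensor $B[\min_v h_v]$ vanishes inside every Ford ball, by (\ref{lin}), and has a positive singular part along the Ford spine. This is the form in which we use polar duality. We need a smooth version, and obtain it from an Eisenstein series. For $p\geq n$ put
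$$E=\Big(\sum_w h_w^{-p}\Big)^{-1/p},\qquad u_v=\frac{h_v}{E},\qquad F_v(t)=\{u_v\leq t\}\quad(1<t<2^{1/p}).$$
Since the horoballs have disjoint interiors, $O(e^{(n-1)R})$ of them meet a ball of radius $R$. Together with (\ref{lin}), this shows that the series converges locally uniformly with all derivatives. Thus $E$ is smooth, positive and $\Gamma$-invariant.

\begin{prop}\label{eis}
\begin{enumerate}
\item $B[E]$ is positive definite.
\item For fixed $t$, the sets $F_v(t)$ are disjoint and locally finite. Each is the region above a smooth graph $z=\zeta_t(X)>\zeta(X)$, and $\Hess u_v$ is positive definite on the tangent spaces of this graph.
\item With $t_0=(3/2)^{1/p}$, we have $\zeta_{t_0}\to\zeta$ uniformly as $p\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The weights $u_w^{-p}$ sum to $1$. Differentiating $E^{-p}=\sum h_w^{-p}$ twice, and using (\ref{lin}), gives
$$B[E]=(p+1)E\sum_w u_w^{-p}\,(d\log h_w-d\log E)^2 .$$
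If this vanished on a unit vector $Z$, the geodesic rays to all parabolic points would make the same angle with $Z$. That contradicts their density.

(2) At any point, at most one of the weights exceeds $1/2$, which gives disjointness. Local finiteness follows from that of the horoballs. By (\ref{ratio}),
\begin{equation}\label{up}
u_v^p=1+\sum_{w\neq v}\Big(\frac{d_w}{|X-X_w|^2+z^2}\Big)^p .
\end{equation}
This has negative $z$-derivative, tends to $1$ as $z\to\infty$, and is at least $2$ on the floor. So $\partial F_v(t)$ is a smooth graph above the floor. Differentiating $Eu_v=h_v$ twice gives
\begin{equation}\label{hessu}
E\Hess u_v=u_vB[E]-dE\otimes du_v-du_v\otimes dE ,
\end{equation}
which is positive definite on $\ker du_v$.

(3) Fix $c>0$. On the graph of $\zeta+c$ we have $|X-X_w|^2+z^2\geq d_w+c^2$, so each fraction in (\ref{up}) is at most $(1+c^2)^{-1}$. The sum is therefore at most $(1+c^2)^{n-p}$ times the sum for $p=n$, which is bounded on this graph. Hence $\zeta<\zeta_{t_0}<\zeta+c$ for large $p$.
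\end{proof}

\begin{prop}\label{spine}
Given $1<t_1<t_2<2^{1/p}$, there is a positive semidefinite Codazzi tensor $B_0$ on $M$ which vanishes on every $F_v(t_1)$, and is positive definite outside the interiors of the $F_v(t_2)$.
\end{prop}

\begin{proof}
Choose a smooth concave function $\omega$ with $\omega(t)=t$ for $t\leq t_1$, and constant for $t\geq t_2$. Then $\omega-t\omega'$ is zero for $t\leq t_1$, nondecreasing, and positive for $t\geq t_2$. Put $h=E\,\omega(u_v)$ on each $F_v(t_2)$, and $h=E\,\omega(t_2)$ elsewhere. This function is smooth and $\Gamma$-invariant. By (\ref{hessu}), on $F_v(t_2)$,
$$B[h]=(\omega-u_v\omega')\,B[E]-E\,\omega''\,du_v^2 .$$
Take $B_0=B[h]$.
\end{proof}

\section{Partially flattened metrics: existence}

From now on we assume the hypothesis of Theorem \ref{main}. By Proposition \ref{eis}(3) we may fix $p$ so that, for each cusp to be filled, every slice of $C_v:=F_v(t_0)$ has area greater than $2\pi$. Let $M^\circ$ be the complement in $M$ of the images of these closed sets $C_v$.

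We work in $\UH_v$ for one such cusp, with the orthonormal frame $e_x=z\partial_x$, $e_i=z\partial_{y_i}$, $e_z=z\partial_z$. It satisfies
\begin{equation}\label{frame}
\nabla_Ze_i=z^{-1}dy_i(Z)\,e_z .
\end{equation}

\begin{defn}
The \emph{flattening tensor} is $Q=\sum_i dy_i\otimes e_i$. As a bilinear form, $Q=|dy|^2/z$.
\end{defn}

It is $P$-invariant and positive semidefinite, and it is Codazzi by (\ref{frame}). We have $g_Q=|dy|^2$. Had we included the $x$-direction, we would have obtained $|dX|^2$, which is the metric that Aitchison puts on the floor.

A second tensor supplies the metric along the slices. Near $\partial C_v$, let $\sigma$ be the signed distance from $\partial C_v$ \emph{measured within the slices}, positive outside $C_v$. It is a smooth $P$-invariant defining function for $\partial C_v$, with $\partial_z\sigma<0$ there. Put
$$h_1=-\tfrac12\sigma^2,\qquad B_1=B[h_1]=d\sigma^2+\sigma\Hess\sigma-\tfrac12\sigma^2g .$$
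By Proposition \ref{eis}(2), $\Hess\sigma$ is positive definite on $T\partial C_v$. So there are constants $c,c'>0$ with $c'd\sigma^2+\Hess\sigma\geq cg$ near $\partial C_v$. Hence $B_1$ is positive definite on a collar $0<\sigma<\delta$. We take $\delta<1$.

\begin{prop}\label{outer}
There is $t_1>t_0$ with the following property. For every $\lambda\in(0,1]$, the manifold $M^\circ$ has a strongly negative metric which equals $g_{Q+\lambda B_1}$ on $F_v(t_1)-C_v$ for the cusps to be filled, and equals $g$ on $F_v(t_1)$ for the others.
\end{prop}

\begin{proof}
Choose $t_0<t_1<t_2<t_3<2^{1/p}$ so that $F_v(t_3)-C_v$ lies in the collar, for each cusp to be filled. Let $B_0$ be given by Proposition \ref{spine}. Let $\chi$ be a smooth nonnegative function of $u_v$, equal to $1$ near $F_v(t_2)$ and supported in the interior of $F_v(t_3)$. On $F_v(t_3)$ define
$$B=B_0+\epsilon\chi\,(Q+\lambda B_1)\qquad\text{or}\qquad B=B_0+\epsilon\chi\, g ,$$
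according as the cusp is to be filled or not, and put $B=B_0$ elsewhere. Then $B$ is positive definite on $M^\circ$. It is Codazzi off the support of $d\chi$, and there Lemma \ref{codazzi} applies.

The support of $d\chi$ is compact, and $B_0$ is positive definite on it. So $g_{B_0}$ is strongly negative there, and $g_B\to g_{B_0}$ there in $C^2$ as $\epsilon\to0$, uniformly in $\lambda$. Fix $\epsilon$ small and take $\epsilon^{-2}g_B$.
\end{proof}

We next describe this metric on the collar. The slice of $C_v$ at $y$ is a cusp bounded by a curve of geodesic curvature $\kappa>0$. By Gauss--Bonnet, the total curvature of this curve equals the area of the slice. Write this area as $2\pi\alpha(y)$, so that $\alpha_0:=\min\alpha>1$.

Define an angle $\theta$ on the curve, increasing with $x$, by requiring that $\alpha\,d\theta$ be $\kappa$ times arclength and that $\theta-2\pi x/|s|$ have mean zero in $x$. Extend $\theta$ to be constant along the normal geodesics in the slice, and put $r=\sigma-\sigma^3/6$. Then $(r,\theta,y)$ are smooth coordinates on the collar modulo $s$, up to and including $r=0$. The group $P$ acts on $(\theta,y)$ just as it acts on $(2\pi x/|s|,y)$.

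\begin{lem}\label{collar}
On the collar,
\begin{equation}\label{shape}
g_{Q+\lambda B_1}=\lambda^2G+\sum_i\big((1+\lambda\psi)\,dy_i+\lambda\,d\eta_i\big)^2 ,
\end{equation}
where the symmetric tensor $G$ and the functions $\psi,\eta_i$ are independent of $\lambda$ and smooth up to $r=0$. On each slice:
\begin{enumerate}
\item $G=dr^2+f^2d\theta^2$, where $f_r\geq\alpha_0$, $f_{rr}>0$, and $f=0$ at $r=0$;
\item $\psi=0$ and $\psi_r>0$ at $r=0$;
\item for $r>0$, the Hessian of $\psi$ with respect to $G$ is positive definite.
\end{enumerate}
\end{lem}

\begin{proof}
Put $G=B_1(\cdot,e_x)^2+B_1(\cdot,e_z)^2$, $\eta_i=-e_ih_1$, and
$$\psi=z^{-1}(h_1+e_zh_1)=h_1h_v-g(\nabla h_1,\nabla h_v).$$
By (\ref{frame}), $B_1(\cdot,e_i)=\psi\,dy_i+d\eta_i$. Also $Q(\cdot,e_i)=dy_i$, and $Q$ annihilates $e_x$ and $e_z$. This proves (\ref{shape}).

A slice is totally geodesic. So $G$ restricts on it to $g_{B'}$, where $B'$ is the tensor $B[h_1]$ computed in the slice. The hyperbolic metric of the slice is $d\sigma^2+J^2d\theta^2$, with $J=\alpha(\kappa^{-1}\cosh\sigma+\sinh\sigma)$. Thus $B'$ is diagonal, with entries $1-\sigma^2/2$ and $\sigma J_\sigma/J-\sigma^2/2$. Hence $G=dr^2+f^2d\theta^2$ with $f=\sigma J_\sigma-\sigma^2J/2$. Since $J_{\sigma\sigma}=J$, we get $f_r=J_\sigma\geq\alpha$ and $f_{rr}=J/(1-\sigma^2/2)>0$. This is (1).

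Part (2) follows from $\psi=-\sigma\,\partial_z\sigma-\sigma^2/2z$.

For (3), note that $\nabla h_v$ is tangent to the slice, and that (\ref{lin}) gives $d\psi=B'(\cdot,\nabla h_v)$ on it. So the $g_{B'}$-gradient of $\psi$ is $B'^{-1}\nabla h_v$. Using the connection in the proof of Lemma \ref{codazzi}, and (\ref{lin}) again, the Hessian of $\psi$ is $h_vB'$. This is positive definite.
\end{proof}

\section{Small slices give negative curvature}

A warped product of a negatively curved surface with Euclidean space is nonpositively curved if the warping function is convex \cite{BO}. We need to let the surface and the function depend on the point of the Euclidean factor. This is possible if the surface is small and the convexity is strict.

\begin{prop}\label{thin}
On an open subset of $\R^2\times\R^{n-2}$, with second coordinate $y$, let $G_\lambda$ be symmetric $2$-tensors and $\psi_\lambda$ functions, smooth jointly in the point and in $\lambda\in[0,\lambda_0)$. Suppose that on every slice $y=\text{const}$, the tensor $G_0$ restricts to a metric of negative curvature, for which $\psi_0$ has positive definite Hessian and no critical points. Then, on any compact subset,
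\begin{equation}\label{adiabatic}
\lambda^2G_\lambda+(1+\lambda\psi_\lambda)^2|dy|^2
\end{equation}
is a strongly negative metric for all sufficiently small $\lambda>0$.
\end{prop}

\begin{proof}
Divide (\ref{adiabatic}) by $\lambda^2$, and replace the coordinate $y$ by $y/\lambda$. Use indices $a,b\in\{1,2\}$ along the slices and $i,j,k,l$ for the rescaled coordinates. Suppressing the subscript $\lambda$, the resulting tensor $\gamma$ has components
$$\gamma_{ab}=G_{ab},\qquad \gamma_{ai}=\lambda G_{ai},\qquad
\gamma_{ij}=(1+2\lambda\psi)\delta_{ij}+\lambda^2(\psi^2\delta_{ij}+G_{ij}).$$
It is positive definite for small $\lambda$, and $\gamma^{ai}=O(\lambda)$.

Each derivative $\partial_i$ produces a factor $\lambda$. So a derivative of a component in which $m$ indices of type $i$ occur altogether is $O(\lambda^m)$, except for the contribution of $2\lambda\psi\delta_{ij}$, which is $O(\lambda^{m-1})$. The Christoffel symbols of the first kind are therefore $O(1)$, $O(\lambda)$, $O(\lambda)$, $O(\lambda^2)$ when they have $0,1,2,3$ indices of type $i$. More precisely,
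$$\Gamma_{a,ij}=-\lambda\,\partial_a\psi\,\delta_{ij}+O(\lambda^2).$$
Substitute these estimates in the formula
\begin{align*}
R_{ABCD}={}&\tfrac12\big(\partial_B\partial_C\gamma_{AD}+\partial_A\partial_D\gamma_{BC}-\partial_A\partial_C\gamma_{BD}-\partial_B\partial_D\gamma_{AC}\big)\\
&+\gamma^{ST}\big(\Gamma_{S,BC}\Gamma_{T,AD}-\Gamma_{S,BD}\Gamma_{T,AC}\big).
\end{align*}
With the curvature $K$, determinant, gradient and Hessian all taken for the slice metric $G_0$, we obtain
\begin{align*}
R_{1212}&=K\det G_0+O(\lambda), & R_{12ai}&=O(\lambda),\\
R_{aibj}&=-\lambda\,(\Hess\psi_0)_{ab}\,\delta_{ij}+O(\lambda^2), & R_{12ij}&=O(\lambda^2),\\
R_{ijkl}&=-\lambda^2|\nabla\psi_0|^2(\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk})+O(\lambda^3), & R_{aijk}&=O(\lambda^2).
\end{align*}
Now use the basis
$$\partial_1\wedge\partial_2,\qquad \lambda^{-1/2}\,\partial_a\wedge\partial_i,\qquad \lambda^{-1}\,\partial_i\wedge\partial_j\quad(i<j)$$
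of $\Lambda^2$. In it, the off-diagonal blocks of the curvature form are $O(\lambda^{1/2})$, and the diagonal blocks converge to negative definite matrices. All estimates are uniform on compact sets.
\end{proof}

\section{Closing the slices: reconstitution of a smooth manifold}

By Lemma \ref{collar}, each slice ends at $r=0$ in a cone point of angle $2\pi\alpha>2\pi$. We round off these points, carrying the convex function $\psi$ along, and then apply Proposition \ref{thin}.

We use the regularized maximum $\mu(a,b)=\frac12(a+b+\nu(a-b))$, where $\nu$ is smooth, even and convex, and equals $|\cdot|$ outside an interval which we may take as small as we please. The function $\mu$ is convex, and its partial derivatives are nonnegative with sum $1$. So if two functions both have positive $r$-derivative, or both have positive second $r$-derivative, or both have positive definite Hessian, the same is true of their regularized maximum.

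\begin{proof}[Proof of Theorem \ref{main}]
We treat each filled cusp in the same way. All choices are $P$-invariant.

\medskip\noindent\emph{Step 1: the discs.}
Choose $r_1>0$ so that $\{0\leq r\leq3r_1\}$ lies in $F_v(t_1)$ and $\psi_r>0$ on it. By Lemma \ref{collar}(2), and since $\alpha_0>1$, we can choose $r_2\in(0,r_1)$ and then $r_0>0$ with
$$\max_{r=r_2}\psi<\min_{r=r_1}\psi,\qquad \sinh(r_2+r_0)<\alpha_0r_2 .$$
Extend the range of $r$ down to $-r_0$, and define
$$\tilde f=\begin{cases}\sinh(r+r_0), & -r_0\leq r\leq0,\\ \mu\big(f,\sinh(r+r_0)\big), & 0\leq r\leq r_2,\\ f, & r\geq r_2.\end{cases}$$
We have $f<\sinh(r+r_0)$ at $r=0$, and $f>\sinh(r+r_0)$ at $r=r_2$. So $\tilde f$ is smooth for a suitable $\mu$, and $\tilde f_r,\tilde f_{rr}>0$ for $r>-r_0$. Put $\tilde G=dr^2+\tilde f^2d\theta^2$. After each circle $r=-r_0$ is collapsed to a point, this is a smooth metric on each slice, of curvature $-\tilde f_{rr}/\tilde f<0$. It is hyperbolic on the disc $r\leq0$.

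The collapse attaches a disc bundle to $M^\circ$. Linear interpolation between $\theta$ and $2\pi x/|s|$ is an equivariant isotopy of circle coordinates, so the resulting manifold is $N$.

\medskip\noindent\emph{Step 2: the warping function.}
Let $\psi^\circ=c_0+c_1\cosh(r+r_0)$. Choose $c_0>0$, and $c_1>0$ small, so that $\psi^\circ>\psi$ at $r=r_2$ and $\psi^\circ<\psi$ at $r=r_1$. On each slice, for $r>-r_0$,
$$\Hess_{\tilde G}\psi^\circ=\psi^\circ_{rr}\,dr^2+\psi^\circ_r\,\tilde f\tilde f_r\,d\theta^2>0 .$$
Define $\tilde\psi$ to be $\psi^\circ$ for $r\leq r_2$, to be $\mu(\psi,\psi^\circ)$ for $r_2\leq r\leq r_1$, and to be $\psi$ for $r\geq r_1$. It is smooth for a suitable $\mu$. For $r\geq r_2$ the tensors $\tilde G$ and $G$ agree on slices. So, by Lemma \ref{collar}(3), $\tilde\psi$ has positive definite Hessian on each slice, and $\tilde\psi_r>0$, throughout $-r_0<r\leq3r_1$.

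\medskip\noindent\emph{Step 3: the outer metric.}
The metric (\ref{shape}) has cross terms of order $\lambda$, which we remove by a change of coordinates. Let $\chi_1(r)$ be a cutoff with compact support in $(0,3r_1)$, equal to $1$ near $[r_1,2r_1]$. With $\eta=(\eta_i)$, the map
$$\Phi_\lambda(x,y,z)=(x,\ y+\lambda\chi_1\eta,\ z)$$
commutes with $P$. For small $\lambda$ it defines a diffeomorphism of $M^\circ$, depending smoothly on $\lambda$, with $\Phi_0$ the identity. Where $\chi_1=1$, put $y'=y+\lambda\eta$. Then
$$(1+\lambda\psi)\,dy+\lambda\,d\eta=(1+\lambda\psi)\,dy'-\lambda^2\psi\,d\eta ,$$
and (\ref{shape}) becomes
$$\lambda^2\Big(G-2\psi(1+\lambda\psi)\,dy'\cdot d\eta+\lambda^2\psi^2|d\eta|^2\Big)+(1+\lambda\psi)^2|dy'|^2 .$$
Push the metric of Proposition \ref{outer} forward by $\Phi_\lambda$. It remains strongly negative. Near $\{r_1\leq r\leq2r_1\}$ it now has the form (\ref{adiabatic}), for families $G_\lambda,\psi_\lambda$ smooth up to $\lambda=0$, with
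$$\psi_0=\psi,\qquad G_0=G-2\psi\,dy\cdot d\eta .$$
In particular, $(G_0,\psi_0)$ and $(\tilde G,\tilde\psi)$ agree on the slices of this region.

\medskip\noindent\emph{Step 4: gluing.}
Let $\chi_2(r)$ equal $1$ near $r\leq r_1$ and $0$ near $r\geq2r_1$. On $\{r\leq2r_1\}$ use the metric (\ref{adiabatic}) formed from
$$\chi_2\tilde G+(1-\chi_2)G_\lambda\qquad\text{and}\qquad\chi_2\tilde\psi+(1-\chi_2)\psi_\lambda .$$
It joins smoothly to the metric of Step 3. At $\lambda=0$ these data restrict on every slice to $(\tilde G,\tilde\psi)$. By Proposition \ref{thin}, the metric is strongly negative on the compact set $\{0\leq r\leq2r_1\}$ once $\lambda$ is small. Fix one such $\lambda$ for all the cusps.

On $\{r\leq0\}$ the metric is locally a warped product $D\times_w\R^{n-2}$. Here $D$ is a disc of curvature $-\lambda^{-2}$, and $w=1+\lambda\psi^\circ$ is a smooth positive function on $D$, with positive definite Hessian, whose only critical point is the centre. By \cite{BO}, the curvature operator is block diagonal with respect to
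$$\Lambda^2TD\ \oplus\ (TD\otimes\R^{n-2})\ \oplus\ \Lambda^2\R^{n-2},$$
with blocks $-\lambda^{-2}$, $-\Hess w/w$ and $-|\nabla w|^2/w^2$. So it is negative definite off the core. On the core it is semidefinite, and its kernel consists of the bivectors tangent to the core. The core is flat, and it is totally geodesic because $\nabla w=0$ there.

Outside a compact set, the metric is that of the unfilled hyperbolic cusps. Hence it is complete.
\end{proof}

\section{The constant 6 is sharp}

The rows of horoballs excluded in Theorem \ref{length} occur along modular surfaces. We use one of genus one.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $L_0$ be the lattice of integral $2\times2$ matrices of trace zero, with the form $\langle U,V\rangle=\mathrm{tr}\,UV$ of signature $(2,1)$. Let $L=L_0\oplus\Z^{n-2}$, with the standard form on the second summand. Realize $\HH^n$ as a sheet of the hyperboloid in $L\otimes\R$. Let $\Gamma$ consist of the automorphisms of $L$ which preserve this sheet and are congruent to $1$ modulo $6$. It is an arithmetic lattice, and its parabolic points are represented by the primitive future isotropic vectors $v\in L$.

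Suppose $\gamma\in\Gamma$ has finite order or fixes such a vector. Its eigenvalues have modulus $1$, so the integral matrix $(\gamma-1)/6$ has all eigenvalues of modulus less than $1$, and is nilpotent. Thus $M=\HH^n/\Gamma$ is a manifold with torus cusps. Take the horoballs $\{-\sqrt2\,\langle\cdot,v\rangle\leq1\}$. The distance between those at $v$ and $w$ is $\log(-\langle v,w\rangle)\geq0$, so their interiors are disjoint.

The group $SL_2(\Z)$ acts on $L$, by conjugation on $L_0$ and trivially on $\Z^{n-2}$. It normalizes $\Gamma$, and its principal congruence subgroup $\Gamma(6)$ maps into $\Gamma$. So the modular surface $S=\HH^2/\Gamma(6)$, a torus with twelve punctures, immerses totally geodesically in $M$. Its parabolic points are the vectors
$$v_{a,c}=\begin{pmatrix}-ac&a^2\\-c^2&ac\end{pmatrix},\qquad \gcd(a,c)=1,\qquad \langle v_{a,c},v_{a',c'}\rangle=-(ac'-a'c)^2 .$$
The class of $v_{a,c}$ modulo $6$ determines $\pm(a,c)$ modulo $6$, and hence the cusp of $S$. So the twelve cusps of $S$ enter twelve different cusps of $M$.

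Seen from $v_{1,0}$, the horoballs at the $v_{m,1}$, $m\in\Z$, have diameter $1$, and each is tangent to the next. So $\left(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\right)$ acts as a translation of length $|\tau|$. Applying it to $v_{0,1}$ shows that it lies in $\Gamma$ only for $\tau\in6\Z$. By the symmetry under $SL_2(\Z)$, every cusp of $S$ therefore determines a slope of length $6$. Fill along these twelve slopes, and along any slopes longer than $6$ at the other cusps, to obtain $N$.

The surface $S$ caps off to a map $T^2\to N$ which meets each of the twelve cores once, transversally. Suppose $N$ had a metric of the kind described. By Eells and Sampson \cite{ES}, a map from a flat torus to a closed nonpositively curved manifold is homotopic to a totally geodesic map. The image of the latter is a point, a closed geodesic, or a flat surface, and a flat surface must lie in a single core. In each case the mod $2$ intersection number with at least one of the twelve cores is zero. This is a contradiction.
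\end{proof}

\section{Horoball diagrams: what can be read off, and what cannot}

Along a circular arc of the floor, $dx/\zeta$ is the angle element at the centre of the circle. So the area of a slice is the sum of the angles subtended by its arcs, and the hypothesis of Theorem \ref{main} can be checked from a picture of the Ford domain. The relative sizes of the cusps may be varied first. In particular, shrinking an unfilled cusp can only increase the Ford areas at the others.

Three limitations should be stated. Our metric is far from the hyperbolic one on the thick part of $M$, so the proof gives no pinching or volume estimate. We treat fillings along circles, which give manifolds, and not the singular fillings of \cite{FM} along tori of higher dimension. Finally, Theorem \ref{sharp} shows that $6$ is the threshold for nonpositive curvature with no flat planes outside the cores. It does not exclude a smaller threshold for nonpositive curvature alone.

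\end{document}
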